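\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb, latexsym, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Abelian varieties of small conductor]
{Ramification estimates and abelian varieties of small conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over $\Q$ of conductor $N$. Mestre deduced from the conjectural analytic properties of $L(A,s)$ that $\dim A$ is bounded in terms of $N$. We prove this unconditionally when $N\leqslant 980$ and $A$ is semistable at $2$. Hence there are only finitely many such $A$ in all dimensions together. We also prove that an abelian variety of prime conductor $p<500$ has dimension at most $2$, and is an elliptic curve if $p<277$.
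\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be an abelian variety over $\Q$ of dimension $g$ and conductor $N=\prod p^{f_p}$. Put $\Gamma=\Gal(\bar\Q/\Q)$. For every prime $p$ fix an inertia subgroup $I_p\subset\Gamma$, and write $I_p^{(v)}$, $v>0$, for its ramification subgroups in the upper numbering of \cite{Se}.

The ramification estimates of Fontaine and Abrashkin \cite{Fo, Ab1, Ab2} grew out of Shafarevich's question whether $N$ can be equal to $1$. They show that $N=1$ forces $g=0$. The natural general form of this theorem is the statement that $g$ is bounded in terms of $N$. Mestre \cite{Me} obtained the inequality $N>10^g$ for $g>0$, assuming the analytic continuation and functional equation of $L(A,s)$; see \cite{Ch} for an automorphic generalisation.

Without such hypotheses, and without assumptions on the torsion of $A$, the results known to us concern a few very small primes of bad reduction, cf.\ \cite{BK1, Ca, Sch, CG}. They are obtained by comparing the discriminant of a division field with Odlyzko's bounds. For an odd prime conductor $p$, the estimate for the root discriminant of $\Q(A[2])$ is $4p^{1/2}$, and it exceeds Odlyzko's constant $4\pi e^\gamma=22.38\dots$ as soon as $p>31$.

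We replace the division field by the \'etale algebra of functions on $A[2]$. If $A$ is semistable at $2$, the root discriminant of this algebra is at most $4N^{1/4}$, whatever the reduction at odd primes may be. The algebra is not a field, so Odlyzko's bounds do not limit its degree. They show instead that a positive proportion of the points of $A[2]$ is defined over one fixed number field, and this is enough to bound $g$. We obtain the following unconditional results.
\medskip

--- There are only finitely many abelian varieties over $\Q$ which are semistable at $2$ and have conductor $N\leqslant 980$ (Theorem \ref{TA}).
\medskip

--- If $N$ is a prime less than $500$ then $g\leqslant 2$ (Theorem \ref{TB}). Together with the work of Brumer and Kramer on surfaces, this shows that $277$ is the least prime conductor of an abelian variety which is not an elliptic curve.
\medskip

We do not obtain the finiteness for every $N$. The number $980$ is the integral part of $(\pi e^\gamma)^4$, and the argument gives nothing beyond it unless the Generalized Riemann Hypothesis (GRH) is assumed.

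The closest earlier work is that of Brumer and Kramer. In \cite{BK2} they used groups generated by transvections, and discriminants of non-Galois subfields of division fields, to study irreducible constituents of $A[2]$. In \cite{BK3} they bounded the number of trivial constituents in terms of extension classes. Section \ref{S4} uses both ideas. Proposition \ref{Pisog} is a form of the isogeny argument found in \cite{Fo, Sch, BK3}.

\section{Discriminants of finite Galois sets}\label{S1}

\subsection{}
Write $d_K$ for the absolute value of the discriminant of a number field $K$. A transitive finite $\Gamma$-set corresponds to a number field. For any finite $\Gamma$-set $X$, let $d(X)$ be the product of the $d_K$ over the orbits of $X$. The conductor-discriminant formula reads
\begin{equation}\label{Econd}
v_p(d(X))=|X|-|X/I_p|+\int_0^\infty\bigl(|X|-|X/I_p^{(v)}|\bigr)\,dv .
\end{equation}

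Call $X$, or the corresponding field, {\it admissible} if $I_2^{(v)}$ acts trivially on $X$ for all $v>1$. By \cite[Th\'eor\`eme A]{Fo}, these groups act trivially on the points of any finite flat commutative group scheme killed by $2$ over $\Z_2$ or over $W(\bar\F_2)$.

Let $K$ be admissible of degree $n$. For a prime $\p\mid 2$ of $K$, let $e_\p$ and $f_\p$ be its ramification index and residue degree, and let $e'_\p$ be the odd part of $e_\p$. Then $\p$ accounts for $f_\p$ orbits of $I_2$ and for $f_\p e'_\p$ orbits of the wild inertia group. So \eqref{Econd} gives
\begin{equation}\label{Etwo}
v_2(d_K)\leqslant 2n-\sum_{\p\mid 2}f_\p(1+e'_\p).
\end{equation}
In particular, an $I_2$-orbit of size $2,3,4,5,6$ contributes at most $2,2,6,4,8$, respectively, to $v_2(d_K)$.

\subsection{}\label{S1.2}
Let $\Theta(x)=9(\sin x-x\cos x)^2/x^6$ be Tartar's function. Let $f(x)$ be either $\Theta(x/b)$ with $b>0$, or $\cosh^{-k}(x/2)$ with $k\in\{2,4\}$. Both $f$ and its Fourier transform are non-negative. Weil's explicit formula for the test function $f(x)/\cosh(x/2)$ therefore gives the following unconditional inequality, cf.\ \cite{Poi, Od}. If $K$ has degree $n$ and $r_1$ real places then
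\begin{equation}\label{Eodl}
\log d_K\geqslant \alpha n+\beta r_1-c+\sum_{\p}w(\mathrm N\p),
\end{equation}
where
$$\alpha=\gamma+\log 4\pi-\int_0^\infty\frac{1-f(x)}{\sinh x}\,dx,\qquad
\beta=\int_0^\infty\frac{f(x)\,dx}{2\cosh^2(x/2)},$$
$$c=4\int_0^\infty f(x)\,dx,\qquad
w(q)=4\log q\sum_{m\geqslant 1}\frac{f(m\log q)}{1+q^m}.$$

For $k=4$ we have $(\gamma+\log4\pi-\alpha,\ \beta,\ c)=(3/4,\ 8/15,\ 16/3)$, and for $k=2$ this triple is $(1/2,\ 2/3,\ 8)$. For $f(x)=\Theta(x/b)$, the inequality $\Theta(x)\geqslant 1-x^2/5$ gives
\begin{equation}\label{Etar}
\alpha\geqslant\gamma+\log4\pi-\frac{7\zeta(3)}{10b^2},\qquad
\beta\geqslant 1-\frac{\pi^2}{15b^2},\qquad c=\frac{12\pi b}{5}.
\end{equation}
We shall use \eqref{Eodl} with the constants below. They are rounded so as to weaken the inequality, and only the terms with $q^m\leqslant 64$ are kept in $w(q)$.
$$
\begin{array}{cc|ccc|ccc}
 & f & \alpha & \beta & c & w(2) & w(4) & w(8)\\ \hline
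\text{(a)} & \cosh^{-4}(x/2) & 2.3582 & 0.533 & 5.334 & 1.01 & 0.47 & 0.14\\
\text{(b)} & \cosh^{-2}(x/2) & 2.6082 & 0.666 & 8 & 1.34 & 0.78 & 0.37\\
\text{(c)} & \Theta(x/2) & 2.8978 & 0.835 & 15.08 & 1.78 & 1.21 & 0.74\\
\text{(d)} & \Theta(x/3) & 3.0147 & 0.926 & 22.62 & 1.78 & 1.21 & 0.74
\end{array}
$$

\begin{Lem}\label{Lodd}
Let $K$ be admissible and let $d'_K$ be the odd part of $d_K$. Let $j$ be the number of primes $\p\mid 2$ of $K$, let $u_\p$ be the odd part of $e_\p f_\p$, and put $S=\sum_{\p\mid2}(1+u_\p)$. Then, for each row of the table,
$$\log d'_K\geqslant(\alpha-\log4)n+\beta r_1-c+S\log2+j\,w(2).$$
Moreover, $S$ is at least twice the sum of the binary digits of $n$.
\end{Lem}

\begin{proof}
By \eqref{Etwo} and \eqref{Eodl} it suffices to check that
$$\bigl(f_\p(1+e'_\p)-(1+u_\p)\bigr)\log2+w(2^{f_\p})\geqslant w(2).$$
The coefficient of $\log 2$ is $0$ if $f_\p=1$, at least $2$ if $f_\p=2,3$, and at least $4$ if $f_\p\geqslant4$. So the inequality is visible from the table. For the last claim, note that the sum of binary digits is subadditive and is at most $(1+u_\p)/2$ for the number $e_\p f_\p$.
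\end{proof}

The next fact is well known.

\begin{Lem}\label{LQi}
An admissible Galois extension $L$ of $\Q$ which is unramified at all odd primes is contained in $\Q(i)$.
\end{Lem}

\begin{proof}
By \eqref{Etwo} and row (b), $[L:\Q]\leqslant 6$. A cubic subfield would have $d_K\leqslant4$, contrary to Minkowski's bound. Hence $L$ has degree $1$, $2$, $4$ or $5$ and is abelian. By admissibility its conductor divides $4$.
\end{proof}

\section{The Galois module $A[2]$}\label{S2}

\subsection{Review of semistable reduction}\label{S2.1}
From now on $A$ is semistable at $2$. Let $T$ be its $2$-adic Tate module and put $V=T/2T=A[2]$.

We recall some facts from \cite[Ch.\ II, III]{FC}. The Raynaud extension $\wt G$ of $A$ over $\Z_2$ is an extension of an abelian scheme by a torus of dimension $f_2$. Over $F=W(\bar\F_2)[1/2]$ this torus splits, and $A(\bar F)=\wt G(\bar F)/\Lambda$ for a lattice $\Lambda\subset\wt G(F)$ of rank $f_2$. The points of the finite flat group scheme $\wt G[2]$ form a subspace $V^f\subset V$ of codimension $f_2$. The points of its connected component form a subspace $V^0\subset V^f$, and $\dim V^f/V^0\leqslant g$.

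The multiplicative part of the $2$-divisible group of $\wt G$ has Tate module $T^m=T\cap U^m$. Here $U^m\subset T\otimes\Q_2$ is a subspace which depends only on the isogeny class of $A$, and $I_2$ acts on it by the cyclotomic character $\chi$.

\begin{Lem}\label{LZ}
Let $W\subset V^f$ be a $\Gamma$-submodule of $V$ which is unramified at all odd primes, and put $W^0=W\cap V^0$. Then $\Gamma$ acts on $W$ through $\Gal(\Q(i)/\Q)$, and it acts trivially on $W^0$ and on $W/W^0$. The closure of $W^0$ in $\wt G[2]$ is of multiplicative type; in particular $W^0\subset T^m/2T^m$.
\end{Lem}

\begin{proof}
The first claim follows from Lemma \ref{LQi}. It shows that $\Gamma$ and $I_2$ have the same image in $\GL(W)$, and that this image is unipotent. So the closure of $W^0$ is a successive extension of connected group schemes of order $2$ over $\Z_2$, that is, of copies of $\mu_2$. Hence it is multiplicative. Finally, $I_2$ acts trivially on multiplicative and on \'etale group schemes killed by $2$.
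\end{proof}

\begin{Lem}\label{Lsemi}
The group $I_2^{(v)}$ acts trivially on $V$ for $v>2$. For $1<v\leqslant2$ it acts through a group of order at most $2$ and fixes $V^f$ pointwise.
\end{Lem}

\begin{proof}
A point of $V$ is represented by a square root in $\wt G(\bar F)$ of some $\lambda\in\Lambda$. Write $\lambda=\lambda_0\lambda_1$, where $\lambda_0\in\wt G(O_F)$ and $\lambda_1$ is a point of the torus whose coordinates are powers of $2$. The square roots of $\lambda_0$ are points of the $2$-torsion of the $1$-motive $[\Z\to\wt G]$, $1\mapsto\lambda_0$. This is a finite flat group scheme over $O_F$, so they are fixed by $I_2^{(v)}$ for $v>1$. The same holds for $V^f$. The point $\lambda_1$ has a square root over $F(\sqrt2)$, and this extension has ramification break $2$.
\end{proof}

\subsection{The discriminant estimate}

\begin{Lem}\label{Lorb}
Let $H$ be a finite group with a normal subgroup $P$ of odd order such that $H/P$ is a cyclic $2$-group. Then for every finite $\F_2[H]$-module $M$,
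$$|M|-|M/H|\leqslant\tfrac14\,|M|\codim M^H,$$
where $M/H$ is the set of orbits.
\end{Lem}

\begin{proof}
Put $\rho(M)=|M/H|/|M|$. Then
$$\rho(M_1\oplus M_2)\geqslant\rho(M_1)\rho(M_2)\geqslant\rho(M_1)+\rho(M_2)-1,$$
so the assertion passes to direct sums. It is also trivial when $\codim M^H$ is $0$ or at least $4$. Since $M=M^P\oplus[P,M]$, two cases remain.

If $M^P=0$ then $\codim M^H=\dim M\ne1$. For $\dim M=2,3$ we need only two orbits, and $\{0\}$ is one of them.

If $P$ acts trivially, we may assume that a generator of $H/P$ acts by one Jordan block, of size $k$. Then $\codim M^H=k-1$. For $k=2,3,4$ the number of orbits is $3,4,6$, which is enough.
\end{proof}

\begin{Prop}\label{Pdisc}
$d(V)^{1/|V|}\leqslant4N^{1/4}$.
\end{Prop}

\begin{proof}
Let $p$ be odd. By the definition of the conductor,
$$f_p=\codim(T\otimes\Q_2)^{I_p}+\int_0^\infty\codim V^{I_p^{(v)}}\,dv,$$
and the first term is at least $\codim V^{I_p}$. Lemma \ref{Lorb} applies to the images of $I_p$ and of all $I_p^{(v)}$. Hence \eqref{Econd} gives $v_p(d(V))\leqslant|V|f_p/4$.

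Let $p=2$. In \eqref{Econd}, the first term and the integral over $(0,1]$ are each at most $|V|$. By Lemmas \ref{Lsemi} and \ref{Lorb}, the rest of the integral is at most $|V|f_2/4$.
\end{proof}

\subsection{Statement of the main theorems}

\begin{Thm}\label{TA}
Up to isomorphism, there are only finitely many abelian varieties over $\Q$, of arbitrary dimension, which are semistable at $2$ and have conductor at most $980$. Under GRH for Dedekind zeta functions, $980$ can be replaced by $15683$.
\end{Thm}

The condition at $2$ holds automatically if $4\nmid N$.

\begin{Thm}\label{TB}
An abelian variety over $\Q$ of prime conductor $p<500$ has dimension at most $2$.
\end{Thm}

Brumer and Kramer \cite[\S1]{BK3} proved that if a semistable abelian surface has odd non-square conductor $N\leqslant500$, then $N$ is one of $249$, $277$, $295$, $349$, $353$, $389$, $415$, $417$, $427$, $461$. They give examples for all these values except $415$ and $417$. An abelian variety of prime conductor is semistable, and the conductor $2$ does not occur \cite{BK1}. So we obtain

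\begin{Cor}
A prime $p<500$ is the conductor of an abelian variety of dimension greater than $1$ if and only if $p\in\{277,349,353,389,461\}$.
\end{Cor}

\section{Proof of Theorem \ref{TA}}\label{S3}

\subsection{Choice of $A$ in its isogeny class}

\begin{Prop}\label{Pisog}
After replacing $A$ by an isogenous variety, we may assume that $T^m/2T^m$ contains no non-zero $\Gamma$-invariant vector of $V$.
\end{Prop}

\begin{proof}
Every $\Gamma$-stable lattice in $T\otimes\Q_2$ is the Tate module of a variety isogenous to $A$. Suppose that none of them has the required property. Then we can build a strictly increasing chain of stable lattices $T_0=T$, $T_{k+1}=T_k+\Z_2\,x_k/2$, with $x_k\in T_k\cap U^m$.

The union of this chain is not finitely generated, so its maximal divisible submodule $U$ is a non-zero $\Gamma$-stable subspace. The union lies in $T+U^m$, hence $U\subset U^m$. So the character $\chi^{-\dim U}\det U$ is unramified at $2$. By class field theory it has finite order. Thus the determinant on $U$ of the Frobenius at a good odd prime $q$ has absolute value $q^{\dim U}$. By Weil's theorem this absolute value is $q^{\dim U/2}$, a contradiction.
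\end{proof}

\subsection{Points of bounded degree}
Fix $N\leqslant980$. Since $(\pi e^\gamma)^4=980.2\dots$, we can choose $B$ with $4N^{1/4}<B<4\pi e^\gamma$. Taking $b$ large in \eqref{Etar}, we find $c>0$ such that
\begin{equation}\label{Easym}
\log d_K\geqslant[K:\Q]\log B-c
\end{equation}
for all number fields $K$. Under GRH such a $c$ exists for every $B<8\pi e^\gamma$, cf.\ \cite{Od}. As $(2\pi e^\gamma)^4=15683.6\dots$, the argument below then applies to all $N\leqslant15683$.

\begin{Prop}\label{Pfield}
There are a finite Galois extension $L/\Q$ and a constant $C$, depending only on $N$, such that $\codim A(L)[2]\leqslant C$ in $V$ for every $A$ of conductor $N$ which is semistable at $2$.
\end{Prop}

\begin{proof}
Put $\eta=c^{-1}\log\bigl(B/(4N^{1/4})\bigr)>0$. Sum \eqref{Easym} over the orbits of $\Gamma$ in $V$ and apply Proposition \ref{Pdisc}. We get
$$\sum_{x\in V}\frac1{[\Q(x):\Q]}=|V/\Gamma|\geqslant\eta|V|.$$
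The points of degree greater than $2/\eta$ contribute at most $\eta|V|/2$ to this sum. So at least $\eta|V|/2$ points have degree at most $2/\eta$.

By the Hermite--Minkowski theorem, only finitely many fields of degree at most $2/\eta$ are unramified outside $2N$. Take for $L$ their compositum and put $C=\log_2(2/\eta)$.
\end{proof}

\subsection{The bound for the dimension}
Choose $A$ as in Proposition \ref{Pisog}. Put
$$W'=A(L)[2]\cap V^f\cap\bigcap_{p\ne2}V^{I_p},\qquad
W=\bigcap_{\sigma\in\Gal(L/\Q)}\sigma W'.$$
The codimension of $W'$ in $A(L)[2]$ is at most $\sum_pf_p\leqslant\log_2N$. Therefore
$$\dim W\geqslant2g-C-[L:\Q]\log_2N.$$
Lemma \ref{LZ} applies to $W$. It shows that $W^0$ consists of $\Gamma$-invariant vectors of $T^m/2T^m$, so $W^0=0$. Hence $W$ embeds into $V^f/V^0$, and $\dim W\leqslant g$. Thus
$$g\leqslant C+[L:\Q]\log_2N.$$
By \cite{Fa, Za}, there are only finitely many abelian varieties over $\Q$ of given dimension with good reduction outside $N$. Theorem \ref{TA} is proved.

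\section{Proof of Theorem \ref{TB}}\label{S4}

Suppose that $A$ has prime conductor $p<500$ and that $g\geqslant3$. By \cite{BK1}, $p$ is odd. So $V=V^f$, and all fields cut out by subquotients of $V$ are admissible. In the numerical estimates we use $\log p<6.2127$, $0.6931<\log2<0.6932$ and $\log 4<1.3863$.

\subsection{The modules $E$ and $R$}\label{S4.1}
The reduction of $A$ at $p$ is semistable of toric rank $1$. Since the conductor $1$ does not occur in positive dimension, $A$ is simple. The division algebra $\mathrm{End}(A)\otimes\Q$ acts on the one-dimensional space of rational characters of the torus, so it equals $\Q$. By \cite{Fa}, $T\otimes\Q_2$ is irreducible.

The image of $I_p$ in $\GL(T)$ is topologically generated by one element $\tau$, where $\tau-1$ has rank $1$ and square $0$. Take $y\ne0$ in the image of $\tau-1$. In this section we choose $A$ in its isogeny class so that $T=\Z_2[\Gamma]y$. Then the class $\bar y$ of $y$ generates $V$, and $(\tau-1)V\subset\F_2\bar y$.

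If $\tau$ were trivial on $V$, then $V$ would be a cyclic module over $\F_2[\Gal(\Q(i)/\Q)]$ by Lemma \ref{LZ}, and $g\leqslant1$. So $(\tau-1)V=\F_2\bar y$. A proper submodule of $V$ does not contain $\bar y$, hence $\tau$ is trivial on it. It follows that
\medskip

$\bullet$\ {\it $V$ has a unique maximal submodule $R$, this submodule is unramified at all odd primes, and $\tau$ acts on $E=V/R$ as a transvection.}
\medskip

By Lemma \ref{LZ}, $E$ is the only non-trivial composition factor of $V$. Since $A$ is isogenous to its dual, $E$ is self-dual.

Put $R^0=R\cap V^0$, $m=\dim R/R^0$ and $m'=\dim R^0$. Let $\cE$ be the quotient of the group scheme $A[2]$ over $\Z_2$ by the closure of $R$. Let $E^0\subset E$ be its connected part, and let $a$ and $a'$ be its \'etale and multiplicative ranks. These ranks are additive in exact sequences, and they coincide for $A[2]$. Therefore
\begin{equation}\label{Ecount}
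2g=\dim E+m+m',\qquad m'-m=a-a'.
\end{equation}

\subsection{The size of $E$}
Let $G$ and $I$ be the images of $\Gamma$ and $I_2$ in $\GL(E)$. Let $H\subset G$ be generated by the conjugates of $\tau$. By Lemma \ref{LQi}, the fixed field of $H$ is $\Q$ or $\Q(i)$.

By Clifford's theorem there are two possibilities. Either $E$ is irreducible under $H$, and then we put $E_1=E$. Or $E=E_1\oplus E_2$ is induced from $\Q(i)$, and $\tau$ is trivial on $E_2$. In both cases the image $H_1$ of $H$ in $\GL(E_1)$ is irreducible and generated by transvections. Also, $E_1$ is self-dual, being the only summand of $E|_H$ on which $\tau$ is non-trivial.

By McLaughlin's classification \cite{McL} of such groups, $\dim E_1=2s$ and $H_1$ is one of the following:
\medskip

--- a symmetric group $S_k$ with $k\in\{2s+1,2s+2\}$, $k\ne4$, acting on the even subsets of $\{1,\dots,k\}$ (modulo the whole set if $k$ is even), the transvections being the transpositions;
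\medskip

--- a classical group $\Sp_{2s}(\F_2)$ or $\mathrm O^\pm_{2s}(\F_2)$ with $s\geqslant3$.
\medskip

We count $S_8=\mathrm O_6^+(\F_2)$ as a classical group. Each of these groups is its own normaliser in $\GL(E_1)$. Indeed, the invariant form of a classical group is unique; and $S_k$ has trivial centraliser, while its automorphisms preserving the transpositions are inner. So $G=H$ when $E_1=E$.

\begin{Prop}\label{Psize}
One of the following holds:

{\rm a)} $\dim E=2$ and $G=S_3$;

{\rm b)} $\dim E=4$ and $G=S_5$ or $S_6$;

{\rm c)} $\dim E=4$, $E$ is induced from $\Q(i)$, and $H=S_3\times S_3$.
\end{Prop}

\begin{proof}
A transitive $H_1$-set $X_1$ defines an admissible field $K$. Its degree is $n=|X_1|$ if $E_1=E$, and $n=2|X_1|$ otherwise. In both cases $d'_K=p^\delta$, where $\delta$ is the number of $2$-cycles of $\tau$ on $X_1$. We apply Lemma \ref{Lodd} to $K$.

Let $H_1=S_k$ and $X_1=\{1,\dots,k\}$, so $\delta=1$. Row (b) gives $\log p>6.7$ for $n=7$, $\log p>7.7$ for $n=9$, and $\log p>6.9$ for $n\geqslant10$. This leaves exactly the cases a)--c).

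Let $H_1$ be classical. There are $2^{s-1}(2^s-1)$ quadratic forms of Arf invariant $1$ which refine the symplectic form on $E_1$. By Witt's theorem, $\Sp$ and $\mathrm O^+$ permute them transitively, while $\mathrm O^-$ fixes one of them and is transitive on the others. Let $X_1$ be the large orbit. The transvection $\tau$ moves exactly the forms which vanish at $\bar y$. Hence
$$\delta=2^{s-2}(2^{s-1}-1)\leqslant|X_1|/4.$$

If $E_1\ne E$ then $n\geqslant54$ and $\delta\leqslant n/8$. Row (b) gives $\log p>8$. So $E_1=E$.

If $s\geqslant5$ then $n\geqslant495$, and row (d) gives
$$\log p>4(1.6284-22.62/495)>6.3 .$$

If $s=4$ then $n=119$ or $120$, $\delta=28$ and $S\geqslant8$. Row (d) gives $28\log p>176$, whereas $28\log p<174$.

If $s=3$ then $n=27$ or $28$, and $\delta\log p=6\log p<37.28$. An involution of $\Sp_6(\F_2)$ fixes $4$, $8$ or $16$ of the $28$ forms \cite{At}, so $r_1\geqslant n-24$. Use row (c).

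--- For $n=28$ we have either $j=1$, $S=8$, or $j\geqslant2$, $S\geqslant6$. Hence $6\log p>30.58+7.32=37.90$.

--- For $n=27$ we have either $j=1$, $S=28$, or $j\geqslant2$, $S\geqslant8$. Hence $6\log p>28.23+9.10=37.33$.

So $H_1$ is not classical.
\end{proof}

\subsection{Extensions of fields defined by $R$}
Define an orbit $X\subset E$ as follows. For $G=S_3$ and $G=S_6$ it consists of all non-zero vectors. For $G=S_5$ it consists of the five subsets with four elements. In case c) it consists of the six non-zero vectors of $E_1$ and $E_2$. Let $K$ be the corresponding field.

Let $R_1\subset R$ be a submodule such that $\Gamma$ acts trivially on $Z=R/R_1$. Put $\wt E=V/R_1$ and let $\wt X\subset\wt E$ be the preimage of $X$. It defines an \'etale $K$-algebra $\wt K$ which is Galois with group $Z$.

\begin{Lem}\label{Lcov}
{\rm a)} $\wt K/K$ is unramified at all odd primes. If $R_1\supset R^0$, it is unramified above $2$ as well. If in addition $\cE$ is connected, all primes above $2$ split completely in it.

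{\rm b)} If $G\ne S_6$ then $\wt K$ is a field. If $G=S_3$ then $i\notin\wt K$.
\end{Lem}

\begin{proof}
a) A linear complement to $Z$ in $\wt E$ which contains the image of $\bar y$ is $I_p$-stable. It identifies $\wt X$ with $X\times Z$ as an $I_p$-set. If $R_1\supset R^0$, then the image of $V^0$ meets $Z$ trivially, and any complement to $Z$ containing this image is $I_2$-stable. If $\cE$ is connected, this image is itself a complement, and it is stable under the decomposition group.

b) Suppose that $\wt K$ is not a field. After enlarging $R_1$ we may assume that $|Z|=2$ and that $\wt X$ is a union of two copies of $X$. Every vector of $\wt X$ generates $\wt E$, because $R$ is the only maximal submodule of $V$. So $\wt E$ is a quotient of $\F_2[X]$; in particular, it is a $G$-module.

For $G=S_5$ the module $\F_2[X]$ is semisimple. In the other two cases $G$ has a normal $3$-subgroup without non-zero invariants in $E$. So in all cases $\wt E\simeq E\oplus Z$. This is impossible, since $V$ has no trivial quotient.

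If $G=S_3$ and $i\in\wt K$, we may similarly assume that $\wt K=K(i)$. Then $\Gamma$ acts on $\wt E$ through $S_3\times\Z/2$, and the normal subgroup of order $3$ gives the same contradiction.
\end{proof}

We shall use the following consequence of class field theory. If $2O_K=\mathfrak a^2\q$ with $\q$ prime, then the narrow class of $\q$ is a square. So $\q$ splits completely in every abelian extension of $K$ of exponent $2$ which is unramified at all finite primes.

\subsection{The case $\dim E=2$}
Here $K$ is a cubic field, and $d_K=p$ or $4p$.

\begin{Lem}\label{Lcub}
$K$ has no extension $K'$ with group $(\Z/2)^2$ which is unramified at all finite primes.
\end{Lem}

\begin{proof}
Suppose that $K'$ exists. If $x,x'\in K^*$ become squares in $K'$, their Hilbert symbol is trivial at every finite place. By reciprocity, the sign vectors of such elements form a self-orthogonal subspace of $\F_2$ or of $\F_2^3$. One coordinate vanishes on any such subspace. So some real place of $K$ splits completely, and $r_1(K')\geqslant4$.

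Row (b) now gives $4\log d_K>25.96$, which excludes $d_K=p$. If $d_K=4p$ then $2O_K=\mathfrak a^2\q$ with $\mathrm N\q=2$. Hence $K'$ has four primes of norm $2$, and $4\log d_K>31.3$. But $4\log 4p<30.4$.
\end{proof}

By Lemmas \ref{Lcov} and \ref{Lcub}, $m\leqslant1$. On the other hand, \eqref{Ecount} gives $m+m'\geqslant4$ and $m'-m\leqslant2$. Hence $m=1$, $m'=3$ and $a=2$. So $\cE$ is \'etale and $d_K=p$.

By Lemma \ref{LZ}, $\dim[\Gamma,R]\leqslant m=1$. So we can choose $R_1$ with $\dim Z=3$. By Lemma \ref{Lcov}, $\wt K(i)/K$ is a field extension with group $(\Z/2)^4$, unramified at all odd primes. This field is admissible and $K$ is unramified at $2$. Over an unramified extension of $\Q_2$, the square root of an element of odd valuation gives ramification break $2$. Therefore $\wt K(i)$ is generated by square roots of elements of $K^*$ all of whose valuations are even.

Modulo squares, such elements form a space of dimension $r_1+r_2+h$. Here $(r_1,r_2)$ is the signature of $K$ and $h$ is the $2$-rank of its class group. Thus $r_1+r_2+h\geqslant4$. By Lemma \ref{Lcub}, $h\leqslant1$. So $K$ is totally real and $h=1$. We obtain a totally real sextic field of discriminant $p^2<250000$. But the least discriminant of such a field is $300125$, by \cite{Poh}.

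\subsection{The case $\dim E=4$, $G\ne S_6$}
The following lemma covers $G=S_6$ as well.

\begin{Lem}\label{Lm}
If $\dim E=4$ then $m\geqslant1$.
\end{Lem}

\begin{proof}
Suppose that $m=0$. Then \eqref{Ecount} gives $a\geqslant a'+2$. Since $E$ is self-dual, $\dim E^I\geqslant a$.

If $a\geqslant3$, then $\dim[I,E]\leqslant1$ and $\codim E^I\leqslant1$. So $I$ is trivial or generated by a transvection.

If $a=2$, then $a'=0$. Every group scheme of order $2$ over $W(\bar\F_2)$ is \'etale or multiplicative, so $E^0$ is an irreducible $I$-module. Hence $E=E^I\oplus E^0$, and $I$ has order $3$.

In case c) of Proposition \ref{Psize}, $I$ contains an element interchanging $E_1$ and $E_2$, which is incompatible with both descriptions. In case b), $I$ is trivial or generated by a transposition or a $3$-cycle. Let $K_0$ be the field of degree $5$ or $6$ attached to the natural action of $G$. Either $d_{K_0}=p$, or $d_{K_0}=4p$ and $K_0$ has a prime of norm $2$. Row (a) gives $\log d_{K_0}>6.98$ in the first case and $\log d_{K_0}>7.99$ in the second. Both are impossible, as $\log4p<7.6$.
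\end{proof}

From now on $R_1$ is a hyperplane of $R$ containing $R^0$. By Lemma \ref{Lcov}, $d(\wt X)=d_K^2$.

Let $G=S_5$. Then $\wt K$ is a field of degree $10$, and row (b) gives $2\log d_K>18.08$. If $v_2(d_K)\leqslant4$ then $2\log d_K<17.98$. So, by \eqref{Etwo}, $2O_K=\p^4\q$ and $v_2(d_K)\leqslant6$, whence $2\log d_K<20.75$. But $\q$ splits in $\wt K$, and a prime of $\wt K$ above $\p$ has norm at most $4$. So row (b) improves to $2\log d_K>21.5$, a contradiction.

In case c), $\wt K$ is a field of degree $12$, and row (b) gives $2\log d_K>23.29$. Since $K$ contains $\Q(i)$, the $I$-orbits in $X$ have sizes $(2,2,2)$, $(4,2)$ or $(6)$. In the first case $v_2(d_K)\leqslant6$ and $2\log d_K<20.75$. In the other two cases $v_2(d_K)\leqslant8$ and $2\log d_K<23.52$. But then $\wt K$ has a prime of norm at most $4$, so $2\log d_K>24.07$. This is again a contradiction.

\subsection{The case $G=S_6$}
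Now $X$ is the set of the $15$ pairs of letters, and $d'_K=p^4$. Put $D=\langle(12),(34),(56)\rangle$ and $z=(12)(34)(56)$. The conjugates of $D$ are the pointwise stabilisers of the Lagrangian planes in $E$. The orbits of $D$ in $X$ have sizes $1,1,1,4,4,4$.

\begin{Lem}\label{LS6}
The orbits of $I$ on the six letters have sizes $(2,2,2)$ or $(6)$.
\end{Lem}

\begin{proof}
Let $K_0$ be the corresponding sextic field, so $d'_{K_0}=p$. Row (a) gives
\begin{equation}\label{Esix}
v_2(d_{K_0})\log2>2.6+\sum_{\p\mid2}w(\mathrm N\p).
\end{equation}
In particular, $I\ne1$. Suppose that the lemma is false and that there is no orbit of size $4$. Then $v_2(d_{K_0})\leqslant4$ and some prime has norm at most $4$. This contradicts \eqref{Esix}.

Suppose that there is an orbit of size $4$. If $I$ were a $2$-group, the connected part of $\cE$ would be multiplicative. Then $[I,E]\subset E^0\subset E^I=[I,E]^\perp$, so $I$ would fix a Lagrangian plane pointwise, and its orbits on letters would have size at most $2$. Hence $I$ acts on the orbit of size $4$ through $A_4$.

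The wild break $l$ of this $A_4$ in the lower numbering is prime to $3$, because the tame inertia acts non-trivially on the wild inertia \cite[Ch.\ IV, Prop.\ 9]{Se}. Admissibility gives $l\leqslant3$. Also, $l$ is the break of a quadratic extension of a field with absolute ramification index $3$, so $l\ne2$. Therefore $l=1$, and the orbit contributes $3+l=4$ to $v_2(d_{K_0})$.

So either $v_2(d_{K_0})=4$ and $K_0$ has a prime of norm $2$, or $v_2(d_{K_0})=6$ and it has two such primes. Both cases contradict \eqref{Esix}.
\end{proof}

By this lemma we may assume that the wild inertia subgroup $P\subset I$ has the orbits $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. Then $P\subset D$. Either $I=P$, or $I$ is transitive on letters and $[I:P]=3$.

\begin{Lem}\label{Lnot}
$\wt K$ is not a field.
\end{Lem}

\begin{proof}
Suppose that it is; its degree is $30$. A complex conjugation fixes at least $8$ vectors of the five-dimensional space $\wt E$. So $r_1(\wt K)\geqslant6$, and row (c) gives $2\log d_K>76.86$.

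If $I=P$, then \eqref{Etwo} gives $v_2(d_K)\leqslant18$, so $2\log d_K<74.66$.

If $I$ is transitive, then \eqref{Etwo} gives $v_2(d_K)\leqslant22$, so $2\log d_K<80.21$. In this case $I$ contains a product of two disjoint $3$-cycles, which has no non-zero fixed vector in $E$. Hence $\cE$ is connected. The three points of $X$ fixed by $D$ form an orbit both of $I$ and of the decomposition group. They give a prime of $K$ of norm $2$, and it splits in $\wt K$ by Lemma \ref{Lcov}. So row (c) improves to $2\log d_K>80.42$.
\end{proof}

\subsection{The end of the proof}
By Lemma \ref{Lnot}, the pairs $\{k,l\}\in X$ have $\Gamma$-equivariant lifts $x_{kl}\in\wt E$. The element $x_{kl}+x_{lr}+x_{kr}\in Z$ does not depend on the three letters $k,l,r$. After adding it to every lift we may assume that it is zero. The lifts generate $\wt E$. So $\wt E$ is the module of all even subsets of $\{1,\dots,6\}$, and $Z$ is spanned by the whole set.

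By the proof of Lemma \ref{Lcov}, there is an $I$-invariant linear form on $\wt E$ which is non-zero on $Z$. Such a form is given by an odd subset, up to complement. Since $I$ fixes no letter, it preserves a partition of the letters into two triples.

If one triple contained an orbit of $P$, then $P$ would fix its third letter. So both triples meet all three orbits of $P$, and this forces $P=\langle z\rangle$. Thus $I$ is cyclic of order $2$ or $6$.

Suppose that $|I|=2$. Then $I$ has three fixed points and six orbits of size $2$ in $X$. So $v_2(d_K)\leqslant12$ and $\log d_K<33.17$. The fixed points give a prime of $K$ of norm $2$, $4$ or $8$, and $r_1(K)\geqslant3$. Row (b) gives $\log d_K>33.49$, a contradiction.

Suppose that $|I|=6$. Then $E'=(z-1)E$ is an irreducible $I$-module of dimension $2$. By \cite[\S\S1.5, 3.3]{Ra}, its closure in $\cE$ over $O_F=W(\bar\F_2)$ is the scheme $t^4=2t$, with zero section $t=0$. So its non-zero points have $v_2(t)=1/3$.

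The field $F'=F(E)$ is cyclic of degree $6$ over $F$. By the Hasse--Arf theorem, the lower break of $z$ is at least $3$. So $z$ acts trivially on $O_{F'}/\pi^4$, where $\pi$ is a uniformiser and $v_2(\pi^4)=2/3$. Hence, for every $x\in E=\cE(O_{F'})$, the point $zx-x\in E'$ vanishes modulo $\pi^4$, and therefore it is zero. So $z$ acts trivially on $E$, which is absurd.

All cases of Proposition \ref{Psize} are excluded, so $g\leqslant2$. Theorem \ref{TB} is proved.

\end{document}
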